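\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Sch}{\mathcal S}
\newcommand{\ren}{\mathrm{ren}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[A K\"ahler Weil-Petersson metric]{A K\"ahler Weil-Petersson metric and renormalized volume in complex dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

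\begin{document}

\begin{abstract}
We construct a K\"ahler metric on the space of Blaschke products of any degree $d\ge2$. It is built from the same density as McMullen's Weil-Petersson metric, and for Fuchsian groups both constructions give the classical metric. Its potential is a renormalized Loewner energy of Julia sets. Like the renormalized volume of quasi-Fuchsian manifolds, this function is a K\"ahler potential on every Bers slice, is non-negative, and vanishes only for round circles. In degree 2, the metric is comparable to the classical Weil-Petersson metric of punctured tori, and its completion adds exactly the parabolic parameters to the main cardioid.

Non-negativity comes from a general inequality: if the pre-image of an analytic Jordan curve under a rational map of degree $d$ is a Jordan curve, then its Loewner energy is at least $d$ times as large.
\end{abstract}

\maketitle
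\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Basic notation}
We write $m$ for the normalized length on the unit circle $S^1$ and $\rho=2/(1-|z|^2)$ for the hyperbolic density on $\D$. Integrals over planar domains are taken with respect to area. Vector fields, quadratic differentials and area densities are pulled back by
$$f^*v=(v\circ f)/f',\qquad f^*\phi=(\phi\circ f)(f')^2,\qquad f^*\alpha=(\alpha\circ f)|f'|^2 .$$
The Schwarzian derivative is denoted by $\Sch$. We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$.

Let $\B_d$ be the space of Blaschke products of degree $d\ge2$ which fix $0$ and $1$. The \emph{mating} $F_{f,g}$ of $f,g\in\B_d$ is a rational map fixing $0,1,\infty$. Its Julia set is a quasicircle through $1$, with sides $\Omega_+\ni0$ and $\Omega_-\ni\infty$. On these sides, it is conformally conjugate to $f|_{\D}$ and to $g|_{S^2\setminus\overline\D}$ by maps that fix $1$. We give $\B_d$ the complex structure of the main hyperbolic component of marked polynomials, through the Bers embedding $f\mapsto F_{f,z^d}$. Mating is then a biholomorphism of $\B_d\times\overline{\B_d}$ onto an open set of rational maps fixing $0,1,\infty$, see \cite{HLP}.

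\subsection{The classical picture}
Three facts underlie much of the geometry of the Weil-Petersson metric on Teichm\"uller space. The metric is K\"ahler \cite{Ah}. On each Bers slice, a potential is given by the Liouville action, or equivalently by the renormalized volume \cite{TT1,KS}, which is minimized exactly at the Fuchsian group \cite{BBB}. Finally, the completion is obtained by pinching curves \cite{Ma,Wo}. The purpose of this paper is to carry these facts across Sullivan's dictionary: the first two in every degree, and the third in degree 2.

Given a smooth path $f_t\in\B_d$ with $f_0=f$, let $\Phi_t:\D\to\Omega_+(F_{f,f_t})$ be the conformal conjugacy, and put
$$v=\frac{d}{dt}\Big|_{t=0}\Phi_t,\qquad \phi=v''',\qquad \alpha=|\phi|^2/\rho^2 .$$
For a Fuchsian group, the corresponding density $\alpha$ is invariant, and the squared Weil-Petersson norm is $4\int_R\alpha$, where $R$ is a fundamental domain. For a Blaschke product, $\alpha$ is not invariant. McMullen \cite{McM1} replaced the integral over $R$ by the limiting average of $\alpha/\rho^2$ over circles $|z|=r\to1$. Ivrii \cite{Iv} proved that the resulting metric on $\B_2$ is incomplete. He also found that it decays at the cusps with exponent $1/4$, whereas the classical exponent is $1/2$.

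\subsection{Main results}
We use a different substitute for the fundamental domain. The Bowen-Series map $f$ of a Fuchsian group may be viewed as a map defined on $\D\setminus R$ which is piecewise an element of the group. Then $\alpha-f^*\alpha$ is the restriction of $\alpha$ to $R$. For a Blaschke product, we therefore define the \emph{renormalized Weil-Petersson metric} by
\begin{equation}\label{eq:def}
\|\dot f\|_{\ren}^2:=4\int_\D(\alpha-f^*\alpha).
\end{equation}
Formally, this is $4(1-d)$ times the divergent integral $\int_\D\alpha$, so even its sign is not apparent.

\begin{theorem}\label{thm:kahler}
For every $d\ge2$, the integral \eqref{eq:def} converges absolutely and defines a real-analytic K\"ahler metric on $\B_d$.
\end{theorem}

To describe the potential, let $I(\gamma)$ be the Loewner energy of a Jordan curve $\gamma$, recalled in Section \ref{sec:background}. Julia sets are too rough to have finite energy, so we approximate them dynamically. We start with an analytic Jordan curve $\gamma_0$ which is essential in a thin annular neighbourhood of the Julia set of $F=F_{f,g}$, and let $\gamma_n=F^{-n}(\gamma_0)$.

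\begin{theorem}\label{thm:volume}
There is a number $\V(f,g)=\V(g,f)$, independent of $\gamma_0$, such that
\begin{equation}\label{eq:expansion}
I(\gamma_n)=C(F,\gamma_0)\cdot d^{\,n}-\frac{\V(f,g)}{d-1}+o(1),\qquad n\to\infty .
\end{equation}
It has the following properties:
\begin{enumerate}
\item[$(a)$] For every $g\in\B_d$, the function $\pi\V(\cdot,g)$ is a K\"ahler potential: its Levi form is $\|\cdot\|^2_{\ren}$.
\item[$(b)$] $\V(f,g)\ge0$, with equality if and only if $f=g$.
\end{enumerate}
\end{theorem}

We call $\V$ the \emph{renormalized volume} of the mating. A closed formula for it is given in \eqref{eq:V}. Part $(b)$ rests on an inequality which involves no iteration:

\begin{theorem}\label{thm:cover}
Let $F$ be a rational map of degree $d$ and $\gamma$ be an analytic Jordan curve which avoids its critical values. If $F^{-1}(\gamma)$ is connected, then
$$I(F^{-1}(\gamma))\ge d\cdot I(\gamma).$$
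\end{theorem}

In degree 2, the multiplier $a=f'(0)\in\D$ is a holomorphic coordinate, and we can determine the metric up to a bounded factor.

\begin{theorem}\label{thm:two}
On $\B_2\cong\D$, we have
$$\|\partial_a\|_{\ren}\asymp\frac{\inf_{k\ge1}|1-a^k|}{(1-|a|)^{3/2}} .$$
\end{theorem}

Write $a=e^{2\pi i\tau}$ with $\im\tau<1$. The numerator is comparable to the length of the shortest vector of $\mathbb Z+\tau\mathbb Z$. Hence the right-hand side is comparable to the model metric $\rho_{1/2}$ of \cite[\S1.2]{Iv}, and thus to the Weil-Petersson metric on the Teichm\"uller space $\mathcal T_{1,1}$. The completion of the latter adds one point for each rational number \cite{Ma,Wo}. This gives:

\begin{corollary}
On $\{\im\tau<1\}$, the renormalized metric is bi-Lipschitz to the classical Weil-Petersson metric on $\mathcal T_{1,1}$. The completion of $\B_2$ adds one point for each root of unity $a$, and no other points.
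\end{corollary}

\begin{remark}
Let $r(a)$ be the conformal radius of the bounded Fatou component of $az+z^2$, measured at the critical point. We will see that $\V=-6\log r(a)$ on the main cardioid. Thus Theorem \ref{thm:two} is a two-sided estimate for $-\Delta\log r(a)$.
\end{remark}

\subsection{A glimpse of the proofs}
Green's formula expresses $I(F^{-1}\gamma)-d\,I(\gamma)$ through the values of the Riemann maps and their derivatives at finitely many points. The expression survives the passage to the Julia set. It also shows that a change of Bers slice alters $\V$ by a pluriharmonic function, so it is enough to compute the Hessian of $\V$ on the diagonal. There, the Schwarz lemma turns it into a sum of two positive integrals.

For Theorem \ref{thm:cover}, we write the Loewner energy as a limit of Gram determinants. A function on $F^{-1}(\gamma)$ is a $\mathbb C^d$-valued function on $\gamma$, and arc length on $F^{-1}(\gamma)$ becomes a matrix weight. In a suitable frame this weight has constant determinant, and Jensen's inequality applies.

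\subsection{Notes and references}
The functional $I$ is, up to a factor $\pi$, the universal Liouville action of Takhtajan and Teo \cite{TT2}, who showed that it is a K\"ahler potential on the Weil-Petersson class of universal Teichm\"uller space. Wang \cite{Wa} identified it with the Loewner energy, and \cite{BBVW} interprets it as a renormalized volume. The growth of $I$ along curves that approximate a domain with corners was studied in \cite{JV}. Our proof of Theorem \ref{thm:cover} relies on Johansson's strong Szeg\H o theorem \cite{Jo}. The upper bound in Theorem \ref{thm:two} uses Ivrii's half-flower gardens \cite{Iv}. In the lower bound, the use of the holomorphic index formula to control short cycles follows McMullen \cite{McM2}.

The metric \eqref{eq:def} differs from McMullen's, as the cusp exponents show. Theorem \ref{thm:two} is the counterpart of Conjecture 1 of \cite{Iv} for the new metric, and we make no claim about the conjecture itself. We also leave the following open.

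\begin{question}
What is the completion of $(\B_d,\|\cdot\|_{\ren})$ for $d\ge3$? Is $\V(f,g)$ coarsely comparable to the distance from $f$ to $g$, as in Brock's theorem \cite{Br}?
\end{question}

\section{Background in Analysis}\label{sec:background}

In this section, we collect formulas for the Loewner energy and two lemmas about conformal maps that depend on parameters.

\subsection{Loewner energy}
Let $\gamma$ be a Jordan curve with sides $\Omega_+\ni0$ and $\Omega_-\ni\infty$. Let $\psi=(\psi_+,\psi_-)$ map these sides conformally onto the sides of $S^1$, fixing $0$ and $\infty$. Set
$$b=\log\frac{\psi}{z},\qquad \ell=\log\frac{z\psi'}{\psi},\qquad \kappa(\gamma)=\re\bigl(b(0)-b(\infty)\bigr),$$
where $\ell(0)=\ell(\infty)=0$. Both $b$ and $\ell$ are holomorphic on $S^2\setminus\gamma$.

Suppose now that $\gamma$ is analytic. For pairs $g=(g_+,g_-)$ and $h=(h_+,h_-)$ of functions holomorphic on $\overline{\Omega}_\pm$, Green's formula gives
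\begin{equation}\label{eq:green}
(g,h):=\frac1\pi\re\int_{S^2\setminus\gamma}g'\,\overline{h'}=\frac1\pi\sum_\pm\oint_{\partial\Omega_\pm}\re h_\pm\;d\im g_\pm .
\end{equation}
The \emph{Loewner energy} is $I(\gamma)=(\log\psi',\log\psi')-4\kappa(\gamma)$. It is invariant under M\"obius transformations and reflections \cite{TT2,Wa}.

We call $g$ \emph{balanced} if $d\im g_+=d\im g_-$ along $\gamma$. In this case, any term common to $\re h_+$ and $\re h_-$ drops out of \eqref{eq:green}. The pair $\ell$ is balanced, because $d\log\psi_\pm$ is purely imaginary along $\gamma$. The following form of the energy also appears in \cite{VW}.

\begin{lemma}\label{lem:energy}
We have $(b,b)=2\kappa(\gamma)$ and $I(\gamma)=(\ell,\ell)-2\kappa(\gamma)$.
\end{lemma}

\begin{proof}
On $\gamma$, $\re b_\pm=-\log|z|$ and $d\im b_\pm=d\arg\psi_\pm-d\arg z$. In the formula for $(b,b)$, the terms with $d\arg z$ cancel, and the rest is $2\kappa$ by the mean value property. Since $\ell$ is balanced, $(\ell,b)=0$. It remains to note that $\log\psi'=\ell+b$.
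\end{proof}

For quadratic differentials on $\D$, we write $\langle\phi_1,\phi_2\rangle=\int_\D\phi_1\overline{\phi_2}\rho^{-2}$ and $\|\phi\|^2=\langle\phi,\phi\rangle$. The monomials are orthogonal, with
\begin{equation}\label{eq:monomial}
\|z^{k-2}\|^2=\frac{\pi}{2(k^3-k)},\qquad k\ge2 .
\end{equation}

\begin{lemma}\label{lem:second}
Let $\gamma_t$ be a real-analytic family of analytic curves with $\gamma_0=S^1$. Suppose that $\psi_{+,t}^{-1}=z+tv+o(t)$, where $v=\sum_{k\ge0}u_kz^{k+1}$. Then
$$\kappa(\gamma_t)=t^2\sum k|u_k|^2+o(t^2),\qquad I(\gamma_t)=\frac{4t^2}{\pi}\|v'''\|^2+o(t^2).$$
\end{lemma}

\begin{proof}
The Riemann maps depend smoothly on $t$ up to the boundary. Write $\psi_{\pm,t}^{-1}=z(1+tu_\pm+o(t))$. The two maps parametrize the same curve, so $\re u_+=\re u_-$ on $S^1$, and $u_-=\mathrm{const}+\sum_{k\ge1}\overline{u_k}z^{-k}$. To first order, $b=-tu_\pm$ and $\ell=-tzu_\pm'$. Up to $o(t^2)$, this gives $(b,b)=2t^2\sum k|u_k|^2$ and $(\ell,\ell)=2t^2\sum k^3|u_k|^2$. Now apply Lemma \ref{lem:energy} and \eqref{eq:monomial}.
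\end{proof}

We will also need the first variation of the energy \cite{TT2,SW}. If $\mu$ is a bounded Beltrami coefficient with compact support in $\Omega_+$, and $w_t$ has dilatation $t\mu$, then
\begin{equation}\label{eq:first}
\frac{d}{dt}\Big|_{t=0}I(w_t(\gamma))=-\frac4\pi\re\int\mu\,\Sch\psi_+ .
\end{equation}

\subsection{Dependence on parameters}
By a \emph{motion}, we mean a family of quasiconformal maps $w_t$ of the sphere fixing $0,1,\infty$, whose dilatations depend holomorphically on $t$ in a ball of $\mathbb C^N$ and vanish at the centre $t=0$. By the Ahlfors-Bers theorem, $w_t(z)$ is holomorphic in $t$. Any holomorphic motion of a subset of the sphere that fixes $0,1,\infty$ extends to a motion over the ball of one third the radius \cite{BR,Mi}.

We use the following observation. \emph{Let $G_t$ be a continuous family of holomorphic functions on the domains $w_t(\Omega)$. If $G_t(w_t(z))$ is holomorphic in $t$ for every $z\in\Omega$, then $G_t(z)$ is holomorphic in $(t,z)$.} Indeed, with $z_t=w_t(z)$ and $t\to s$,
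$$G_t(z_s)-G_s(z_s)=\bigl[G_t(z_t)-G_s(z_s)\bigr]-\bigl(G_s'(z_s)+o(1)\bigr)(z_t-z_s).$$

\begin{lemma}\label{lem:conj}
Let $F_t$ and $\tilde F_t$ be holomorphic families of matings, and suppose that for each $t$ there is a conformal conjugacy $\Psi_t:\Omega_+(F_t)\to\Omega_+(\tilde F_t)$ fixing $1$. Then $\Psi_t(z)$ is holomorphic in $(t,z)$. The same is true for $\Omega_-$.
\end{lemma}

\begin{proof}
Near a given parameter, extend the holomorphic motions of the two Julia sets to motions $w_t$ and $\tilde w_t$. Define $W_t=\Psi_t\circ w_t\circ\Psi_0^{-1}$ on $\Omega_+(\tilde F_0)$, and $W_t=\tilde w_t$ elsewhere. The two definitions agree on the Julia set, where both are the orientation-preserving conjugacy that fixes $1$. Quasicircles are removable, so $W_t$ is quasiconformal. Its dilatation is holomorphic in $t$, so it is a motion. The observation applies to $\Psi_t\circ w_t=W_t\circ\Psi_0$.
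\end{proof}

We write $\gamma_n\to\gamma$ if both sides of $\gamma_n$ converge to those of $\gamma$ in the Carath\'eodory topology.

\begin{lemma}\label{lem:analytic}
Suppose that $\gamma_n\to\gamma$, that $w_{n,t}$ are motions over a fixed ball, and that $K\subset S^2\setminus\gamma$ is compact. There is an $r>0$ with the following property. For large $n$ and suitably rotated Riemann maps, the functions $b$ and $\ell$ of the curve $w_{n,t}(\gamma_n)$ are the restrictions to $s=\overline t$ of holomorphic functions of $(t,s,z)$. These are defined for $|t|,|s|<r$ and $z$ near $K$, and are bounded uniformly in $n$.
\end{lemma}

\begin{proof}
Let $\psi_n$ be the interior Riemann map of $\gamma_n$ and $\mu_{n,t}$ be the dilatation of $w_{n,t}$. Let $W_{t,s}$ be the motion whose dilatation is $(\psi_n)_*\mu_{n,t}$ on $\D$, and is the reflection of $(\psi_n)_*\mu_{n,\overline s}$ outside. The map $W_{t,s}\circ\psi_n\circ w_{n,t}^{-1}$ is conformal, and it is holomorphic in $(t,s,z)$ by the observation. For $s=\overline t$, it is a Riemann map, since $W_{t,\overline t}$ preserves $S^1$. By the Schwarz lemma, all dilatations are $O(|t|+|s|)$. For small $r$, the map is therefore uniformly close to $\psi_n$ on a given compact set, which gives the bounds. The exterior is treated in the same way.
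\end{proof}

\section{The Energy of a Pre-image}

In this section, we compute how the Loewner energy changes under a rational map, and we construct the renormalized volume.

Let $F$ and $\gamma_0$ be as in Theorem \ref{thm:cover}, and let $\gamma_1=F^{-1}(\gamma_0)$. We mark the objects attached to $\gamma_j$ by the index $j$. Each side of $\gamma_1$ is mapped properly onto a side of $\gamma_0$ with degree $d$. After M\"obius changes of coordinates in the domain and range, both curves separate $0$ from $\infty$, and $F$ fixes these two points. Put $D_F=zF'/F$ and let $E=\sum n_p[p]$ be the divisor of $D_F$. It is supported on the critical points, zeros and poles of $F$. We write $g(E)=\sum n_p\,g(p)$.

\begin{theorem}\label{thm:formula}
With the above normalization,
\begin{equation}\label{eq:formula}
I(\gamma_1)-d\,I(\gamma_0)=2\re(\ell_1+\ell_0\circ F)(E)+2d\,\kappa(\gamma_0)-2\kappa(\gamma_1).
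\end{equation}
\end{theorem}

\begin{proof}
The maps $f_\pm=\psi_{0,\pm}\circ F\circ\psi_{1,\pm}^{-1}$ are Blaschke products, so the functions $\Delta_\pm=D_{f_\pm}\circ\psi_{1,\pm}$ are positive on $\gamma_1$. Let $h=\ell_0\circ F-\ell_1$. By the chain rule, $e^{h_\pm}=\Delta_\pm/D_F$. In particular, $\Delta_\pm$ has the same divisor as $D_F$ on its side of $\gamma_1$. If $g$ is balanced, the common term $\log|D_F|$ drops out of \eqref{eq:green}, and
$$(g,h)=\frac1\pi\sum_\pm\im\oint\log\Delta_\pm\,dg=-\frac1\pi\sum_\pm\im\oint g\,\frac{d\Delta_\pm}{\Delta_\pm}=-2\re g(E).$$
Take $g=\ell_1+\ell_0\circ F$, which is balanced. Then $(g,h)=d\,(\ell_0,\ell_0)-(\ell_1,\ell_1)$, and Lemma \ref{lem:energy} finishes the proof.
\end{proof}

Now let $F=F_{f,g}$, and let $\psi,b,\ell$ be attached to its Julia set $J$. Choose $r<1$ so that the annulus
$$A=S^2\setminus\bigl(\{|\psi_+|\le r\}\cup\{|\psi_-|\ge1/r\}\bigr)$$
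contains no critical values. In Theorem \ref{thm:volume}, we allow $\gamma_0$ to be any essential analytic Jordan curve in such an annulus. By the Schwarz lemma, $F^{-1}(A)\subset A$. This set covers $A$, and it is connected since each of its components meets $J$. Hence the $F^{-n}(A)$ are nested annuli which shrink to $J$. The $\gamma_n$ are therefore Jordan curves, and $\gamma_n\to J$. By \eqref{eq:formula}, the numbers $e_n=I(\gamma_{n+1})-d\,I(\gamma_n)$ converge to
\begin{equation}\label{eq:V}
\V(f,g):=2\re(\ell+\ell\circ F)(E)+2(d-1)\,\kappa(J).
\end{equation}
Solving the recursion gives $I(\gamma_n)=Cd^{\,n}-\sum_{k\ge n}e_kd^{\,n-k-1}$, which proves \eqref{eq:expansion}. Reflection in $S^1$ conjugates $F_{f,g}$ to $F_{g,f}$, so $\V$ is symmetric.

\subsection*{Degree two}
A quadratic rational map becomes $z^2$ after M\"obius changes of coordinates in the domain and range. Then $E=0$ and $\kappa(\gamma_0)=2\kappa(\gamma_1)$. If $M$ is a M\"obius map which sends the critical points to $0$ and $\infty$, we obtain
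\begin{equation}\label{eq:Vtwo}
e_n=6\,\kappa(M(\gamma_{n+1})),\qquad \V=6\,\kappa(M(J)).
\end{equation}
The Julia set of $az+z^2$ has capacity $1$, so in this case $\V=-6\log r(a)$.

\begin{remark}
The set $M(J)$ is invariant under $z\mapsto-z$. Hence the geodesic of $\mathbb H^3$ that joins the critical points meets the convex hull of $J$ in a segment of length $\log(\max_{M(J)}|z|/\min_{M(J)}|z|)$. By Koebe's quarter theorem, this length differs from $\V/6$ by at most $\log16$.
\end{remark}

\section{The K\"ahler Property}

In this section, we prove Theorem \ref{thm:kahler} and part $(a)$ of Theorem \ref{thm:volume}.

\subsection{Changing the Bers slice}

\begin{lemma}\label{lem:slice}
For $g,\tilde g\in\B_d$, the function $\V(\cdot,g)-\V(\cdot,\tilde g)$ is pluriharmonic.
\end{lemma}

\begin{proof}
Split \eqref{eq:V} as $\V_++\V_-$ according to the side of $J$. Thus
$$\V_+=2\re\bigl[(\ell_++\ell_+\circ F)(E_+)+(d-1)\,b(0)\bigr],$$
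where $E_+$ is the part of $E$ in $\Omega_+$. The divisor $E$ varies holomorphically with $f$. By the residue theorem, the sum over $E_\pm$ of a jointly holomorphic function is holomorphic in $f$.

The map $\psi_-$ conjugates $F_{f,g}$ to the fixed map $g$, so it is holomorphic in $f$ by Lemma \ref{lem:conj}. Hence $\V_-(\cdot,g)$ is pluriharmonic, and so is $\V_-(\cdot,\tilde g)$.

The conjugacy $\Psi:\Omega_+(F_{f,g})\to\Omega_+(F_{f,\tilde g})$ is also holomorphic in $f$. It carries one divisor $E_+$ to the other, and $\psi_+=\tilde\psi_+\circ\Psi$. With $\lambda=\log(z\Psi'/\Psi)$, the chain rule gives
$$\V_+(f,g)-\V_+(f,\tilde g)=2\re\bigl[(\lambda+\lambda\circ F_{f,g})(E_+)+(d-1)\log\Psi'(0)\bigr],$$
which is pluriharmonic.
\end{proof}

\subsection{The Hessian on the diagonal}
Let $\vartheta=(\rho\circ f)|f'|/\rho$. By the Schwarz lemma, $\vartheta<1$ on $\D$. Near $S^1$, the function $\vartheta$ is real-analytic and invariant under reflection, and it equals $1$ on the circle. It follows that $(1-\vartheta^2)\rho^2$ is bounded.

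\begin{theorem}\label{thm:hessian}
The function $\V(f,\cdot)$ is real-analytic near $f$, and
$$\V(f,f_t)=\frac{t^2}{\pi}\|\dot f\|^2_{\ren}+O(t^3).$$
The integral \eqref{eq:def} converges absolutely, and
\begin{equation}\label{eq:squares}
\frac14\|\dot f\|_{\ren}^2=\|\phi-f^*\phi\|^2+\int_\D(1-\vartheta^2)\,f^*\alpha .
\end{equation}
\end{theorem}

\begin{proof}
Implicit constants in this proof may depend on $f$ and $\dot f$, but not on $n$.

\emph{Step 1: Approximation.} For $g$ in a small ball around $f$, we may take $\gamma_0=S^1$. The curves $\gamma_n(g)=F_{f,g}^{-n}(S^1)$ move holomorphically with $\overline g$ over this ball, and all of them are equal to $S^1$ when $g=f$. Extend these holomorphic motions to motions of the sphere. By Lemma \ref{lem:analytic} and \eqref{eq:formula}, the functions $e_n(g)$ extend to uniformly bounded holomorphic functions on a fixed complexified neighbourhood of $f$. By Montel's theorem, $\V(f,\cdot)$ is real-analytic near $f$, and $e_n\to\V(f,\cdot)$ with all derivatives.

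We may assume that the path $f_t$ is real-analytic. Let $\Phi_{n,t}$ map $\D$ conformally onto the inside of $\gamma_n(f_t)$, fixing $0$ and $1$. Let $v_n$ be its derivative at $t=0$, and put $\phi_n=v_n'''$ and $\alpha_n=|\phi_n|^2/\rho^2$. The proof of Lemma \ref{lem:analytic} extends $\Phi_{n,t}$ to a normalized quasiconformal map with dilatation $O(|t|)$. Hence $\Phi_{n,t}\to\Phi_t$, and by Montel's theorem, $v_n\to v$ locally uniformly. It also follows that $v_n$ extends to a vector field which vanishes at $0,1,\infty$ and has $\|\overline\partial v_n\|_\infty\lesssim1$. The usual estimates for the Cauchy transform give
\begin{equation}\label{eq:bounds}
|v_n|\lesssim1,\qquad |v_n'|\lesssim\log\frac{e}{1-|z|},\qquad|\phi_n|\lesssim\rho^2\qquad\text{on }\D .
\end{equation}
By Lemma \ref{lem:second},
\begin{equation}\label{eq:Nn}
\V(f,f_t)=\frac{4t^2}{\pi}\lim_{n\to\infty}N_n+O(t^3),\qquad N_n:=\|\phi_{n+1}\|^2-d\,\|\phi_n\|^2 .
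\end{equation}

\emph{Step 2: An orthogonality relation.} Put $F_t=F_{f,f_t}$. We have $F_t\circ\Phi_{n+1,t}=\Phi_{n,t}\circ B_{n,t}$, where the $B_{n,t}$ are Blaschke products and $B_{n,0}=f$. Differentiating, we obtain
$$v_{n+1}=f^*v_n+y_n,\qquad y_n=(\dot B_n-\dot F)/f'.$$
Here $y_n$ lies in the finite-dimensional space $\mathcal Y$ of rational vector fields whose polar divisor is at most the critical divisor of $f$. Since the $v_n$ converge, the $y_n$ are bounded in $\mathcal Y$.

For a vector field $x$ on $S^1$, let $x^\#=z^2\overline x$. Since $zf'/f$ is real on $S^1$, we have $(f^*x)^\#=f^*(x^\#)$. The critical divisor of $f$ is symmetric in $S^1$, so $\mathcal Y^\#=\mathcal Y$. For $p$ and $x$ holomorphic on $\overline\D$, equation \eqref{eq:monomial} shows that
$$\langle p,x'''\rangle=\frac1{4i}\oint_{S^1}p\,x^\#\,dz .$$
The factor $(f')^2$ in $f^*\phi_n$ cancels the poles of $y_n^\#$, so $\oint f^*\phi_n\cdot y_n^\#\,dz=0$. Therefore
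$$\langle f^*\phi_n,\phi_{n+1}\rangle=\frac1{4i}\oint f^*\bigl(\phi_nv_n^\#\,dz\bigr)=d\,\|\phi_n\|^2 .$$
Put $r_n=\phi_{n+1}-f^*\phi_n$, so that $\|r_n\|^2=N_n-d\|\phi_n\|^2+\|f^*\phi_n\|^2$. Since $d\|\phi_n\|^2=\int f^*\alpha_n$ and $\|f^*\phi_n\|^2=\int\vartheta^2f^*\alpha_n$, we find
\begin{equation}\label{eq:squaresn}
N_n=\int_\D(\alpha_{n+1}-f^*\alpha_n)=\|r_n\|^2+\int_\D(1-\vartheta^2)\,f^*\alpha_n .
\end{equation}

\emph{Step 3: Passing to the limit.} With $x=f^*v_n$, the infinitesimal chain rule for the Schwarzian derivative reads $f^*\phi_n=x'''+2\,\Sch f\cdot x'+(\Sch f)'x$. Thus
$$r_n=y_n'''-2\,\Sch f\cdot x'-(\Sch f)'x .$$
There are no critical points near $S^1$, so \eqref{eq:bounds} gives $|r_n|\lesssim\log\frac e{1-|z|}$ on $\D$. Moreover,
$$(1-\vartheta^2)f^*\alpha_n\lesssim(1-\vartheta^2)\rho^2\lesssim1,\qquad
|\alpha_{n+1}-\vartheta^2f^*\alpha_n|\le\frac{|r_n|\,(|\phi_{n+1}|+|f^*\phi_n|)}{\rho^2}\lesssim|r_n| .$$
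All integrands in \eqref{eq:squaresn} therefore have integrable majorants. The theorem follows from \eqref{eq:Nn} by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kahler} and Theorem \ref{thm:volume}$(a)$]
By \eqref{eq:squares}, $\|\dot f\|^2_{\ren}\ge0$, and equality forces $\phi=0$. In that case, $v$ is a M\"obius vector field, and $\dot F=v\circ f-f'v$ is tangent to the conjugacy class of $f$. Since the $F_t$ are normalized by three simple fixed points, $\dot F=0$, and so $\dot f=0$. Thus the form is positive definite.

By Lemma \ref{lem:conj}, $v$ depends antilinearly on $\dot f$, so the form is Hermitian. By Theorem \ref{thm:hessian}, it is the Levi form of $\pi\V(f,\cdot)=\pi\V(\cdot,f)$ at the point $f$. For any $g$, Lemma \ref{lem:slice} shows that $\pi\V(\cdot,g)$ is real-analytic near $f$ and has the same Levi form there. As $f$ is arbitrary, $\pi\V(\cdot,g)$ is a global real-analytic potential.
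\end{proof}

\section{Positivity of the Renormalized Volume}

In this section, we prove Theorem \ref{thm:cover} and part $(b)$ of Theorem \ref{thm:volume}.

\subsection{Gram determinants}
Let $\gamma\subset\mathbb C$ be an analytic Jordan curve. Johansson \cite{Jo} proved that
\begin{equation}\label{eq:johansson}
\lim_{n\to\infty}\frac{\det\bigl(\int_\gamma z^j\overline z^k|dz|\bigr)_{0\le j,k<n}}{(2\pi)^n\capa(\gamma)^{n^2}}=e^{I(\gamma)/24}.
\end{equation}
(The limit is a Fredholm determinant of the Grunsky operator, which is expressed through $I$ in \cite{TT2}.) We restate this in a form that does not single out polynomials.

In $L^2(\gamma,|dz|)$, let $\Hh_+$ be the closure of the functions holomorphic on $\overline\Omega_+$. Let $\Hh_-$ be the closure of the functions holomorphic on $\overline\Omega_-$ that vanish at $\infty$. Then $\Hh_+\cap\Hh_-=0$. For a finite-dimensional space $V\subset\Hh_+$, let $Z(V)$ be the Gram determinant of a basis of $V$ in $L^2$, divided by the Gram determinant of the same basis in $L^2/\Hh_-$. Let $\mathcal P_n$ be the space of polynomials of degree less than $n$.

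\begin{lemma}\label{lem:gram}
We have $\sup_VZ(V)=\lim_nZ(\mathcal P_n)=e^{I(\gamma)/24}$.
\end{lemma}

\begin{proof}
The number $Z(V)$ is the product of the eigenvalues of the $L^2$ form relative to the quotient form. These eigenvalues are at least $1$, so by the min-max principle, $Z$ is monotone under inclusion. It is also continuous in $V$, and polynomials are dense in $\Hh_+$. This proves the first equality.

The functions $\chi_k=\psi_-^k\sqrt{\psi_-'}$, $k\in\mathbb Z$, form an orthogonal basis of $L^2$ with $\|\chi_k\|_{L^2}^2=2\pi$, and those with $k<0$ span $\Hh_-$. If $\psi_-'(\infty)>0$, then $z^k=\capa(\gamma)^{k+1/2}\chi_k$ plus terms of lower index. Hence the denominator in \eqref{eq:johansson} is the Gram determinant of $1,\dots,z^{n-1}$ in $L^2/\Hh_-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
We keep the normalization of Theorem \ref{thm:formula}. Write $F=A/B$ in lowest terms, with $A$ monic of degree $d$ and $\deg B<d$. Define $\Theta:L^2(\gamma_0)^d\to L^2(\gamma_1)$ by
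$$\Theta(R_0,\dots,R_{d-1})(y)=\frac1{B(y)}\sum_{j=0}^{d-1}y^jR_j(F(y)).$$
The zeros of $B$ lie outside $\gamma_1$, so $\Theta(\Hh_+^d)\subset\Hh_+$. If $R_j$ vanishes at $\infty$, then $R_j(F)/B=O(1/A)$ near each pole of $F$, including $\infty$. Hence $\Theta(\Hh_-^d)\subset\Hh_-$. Changing variables,
$$\|\Theta R\|_{L^2}^2=\int_{\gamma_0}R^*WR\;|dx|,\qquad W_{jk}(x)=\sum_{F(y)=x}\frac{\overline y^{\,j}y^k}{|B(y)|^2|F'(y)|} .$$

We claim that $\det W$ is a positive constant. The pre-images $y_i$ of $x$ are the roots of the monic polynomial $A-xB$, and $B(y_i)F'(y_i)=(A-xB)'(y_i)$. By Vandermonde's formula,
$$\det W(x)=\frac{\prod_{i\ne j}|y_i-y_j|}{\prod_i|B(y_i)|^2|F'(y_i)|}=\frac1{\prod_i|B(y_i)|}=\frac1{|\mathrm{Res}(A,B)|} .$$
After multiplying $\Theta$ by a constant, we may assume that $\det W=1$. We now compare the two Gram determinants of $N=\mathcal P_n^d$ with those of $\Theta N$.

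Let $\Pi$ be the orthogonal projection of $L^2(\gamma_0)^d$ onto $N$. The map $\Theta$ multiplies the Gram determinant in $L^2$ by $\det(\Pi W|_N)$. Apply Jensen's inequality in an orthonormal eigenbasis of $\Pi W|_N$. If $\{p_k\}$ is an orthonormal basis of $\mathcal P_n$, we obtain
$$\log\det(\Pi W|_N)\ge\tr\bigl(\Pi\log W|_N\bigr)=\sum_k\int_{\gamma_0}|p_k|^2\,\tr\log W\;|dx|=0 .$$

For the quotient norm, we use the Wiener-Masani theorem \cite{WM}: a smooth positive definite matrix function on $\gamma_0$ can be written as $W=G^*G$, where $G$ and $G^{-1}$ are bounded and holomorphic outside $\gamma_0$. By the maximum principle, $|\det G|\equiv1$. Since $G\Hh_-^d=\Hh_-^d$,
$$\dist(\Theta R,\Hh_-)\le\inf_{S\in\Hh_-^d}\|G(R-S)\|_{L^2}=\dist(GR,\Hh_-^d).$$
Multiplication by $G$ acts on $(N+\Hh_-^d)/\Hh_-^d$ by a block triangular matrix with diagonal blocks $G(\infty)$. Its determinant has modulus $1$. Hence $\Theta$ does not increase the Gram determinant in the quotient.

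Together, the two estimates give $Z(\Theta N)\ge Z(\mathcal P_n)^d$. The theorem follows from Lemma \ref{lem:gram} as $n\to\infty$.
\end{proof}

\subsection{The case of equality}

\begin{proof}[Proof of Theorem \ref{thm:volume}$(b)$]
By Theorem \ref{thm:cover}, $\V=\lim e_n\ge0$, and taking $\gamma_0=S^1$ shows that $\V(f,f)=0$. Suppose that $\V(f,g)=0$ and let $F=F_{f,g}$. Take a bounded Beltrami coefficient $\mu$ with compact support in $\Omega_+$. Let $w_t$ and $\tilde w_t$ be the motions with dilatations $t\mu$ and $tF^*\mu$. The maps $w_t\circ F\circ\tilde w_t^{-1}$ form a holomorphic family of rational maps, so for large $n$,
$$e_n(t):=I(\tilde w_t(\gamma_{n+1}))-d\,I(w_t(\gamma_n))\ge0 .$$
By \eqref{eq:formula} and Lemma \ref{lem:analytic}, the second derivatives of $e_n(t)$ are uniformly bounded near $t=0$. Since $e_n(0)\to0$, it follows that $e_n'(0)\to0$. By \eqref{eq:first}, this means that $\re\int\mu\,(F_*\Sch\psi_+-d\,\Sch\psi_+)=0$, where $F_*$ is the push-forward of quadratic differentials. As $\mu$ is arbitrary, $F_*\Sch\psi_+=d\,\Sch\psi_+$.

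The relation $\psi_+\circ F=f\circ\psi_+$ gives $F^*\Sch\psi_++\Sch F=\psi_+^*\Sch f+\Sch\psi_+$. Applying $F_*$, we conclude that
$$F_*\Sch F=\psi_+^*(f_*\Sch f)\qquad\text{on }\Omega_+ .$$
Both $F_*\Sch F$ and $f_*\Sch f$ are rational quadratic differentials. They are non-zero, because a critical point of local degree $k$ contributes $-\frac12(k-1/k)$ to the double pole at its critical value. Choose $x\in J$ so that $x$ and $\psi_+(x)$ are regular points of these differentials. In their natural coordinates, $\psi_+$ has the form $\pm z+\mathrm{const}$, so $J$ is an analytic arc near $x$. By a theorem of Fatou (see \cite{ES}), a Julia set with a relatively open smooth arc lies in a circle. Then $F$ commutes with the reflection in this circle, and $f=g$.
\end{proof}

\section{Degree Two: the Upper Bound}

In this section and the next, we prove Theorem \ref{thm:two}. By compactness, we may assume that $|a|\ge1/2$. All implicit constants are now absolute. After conjugating by a rotation,
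$$f(z)=z\cdot\frac{z+a}{1+\overline az},\qquad\text{and we set}\qquad\epsilon=1-|a|^2,\quad\sigma=\inf_{k\ge1}|1-a^k| .$$
We have $\epsilon\lesssim\sigma\lesssim\sqrt\epsilon$, the second inequality being Minkowski's theorem for $\mathbb Z+\tau\mathbb Z$.

\subsection{The critically-centered coordinate}
The critical point $c\in\D$ satisfies $a=-2c/(1+|c|^2)$, so $\sqrt\epsilon=(1-|c|^2)/(1+|c|^2)$. Let $\hat c=c/|c|$ and $\zeta=(z-c)/(1-\overline cz)$. The deck involution $\iota(z)=-(z+a)/(1+\overline az)$ of $f$ becomes $\zeta\mapsto-\zeta$.

\begin{lemma}\label{lem:normtwo}
If $v=\sum_{k\ge-1}u_k\zeta^{k+1}\,\partial_\zeta$, then $\|\dot f\|^2_{\ren}=6\pi\sum_{k\ge2}k|u_k|^2$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:Vtwo} and Lemma \ref{lem:second} to the curves $\gamma_{n+1}(f_t)$ from the proof of Theorem \ref{thm:hessian}. Moving the critical points to $0$ and $\infty$, and centering the Riemann maps there, changes $v_{n+1}$ by a M\"obius field and makes it odd. This does not affect the coefficients with $k\ge2$. Hence $e_n=6t^2\sum_{k\ge2}k|u_k(v_{n+1})|^2+o(t^2)$. By \eqref{eq:bounds}, $v_n'\to v'$ in $L^2(\D)$, so we may let $n\to\infty$.
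\end{proof}

Suppose that $\dot f$ is represented by an invariant Beltrami coefficient $\mu$ on $\D$. Then $\overline\partial v$ is the reflection of $\mu$, so $|u_k|=\frac1\pi|\int_\D\mu\,\zeta^{k-2}|$ for $k\ge2$. By Bessel's inequality,
\begin{equation}\label{eq:bessel}
\|\dot f\|_{\ren}^2\lesssim\int_\D|\mu|^2\,|d\zeta|^2 .
\end{equation}
We also need the identity
\begin{equation}\label{eq:height}
\frac{1-|f(z)|^2}{1-|z|^2}=1+\frac{\epsilon|z|^2}{|1+\overline az|^2}=1+\biggl|\frac{\zeta+c}{1-\overline c\zeta}\biggr|^2 .
\end{equation}
For the second equality, note that the two M\"obius maps have the same zero and the same pole, and that $\epsilon/|1+\overline ac|^2=|\iota'(c)|=1$.

\subsection{The area of a garden}
We recall a construction from \cite[\S\S4--5]{Iv}. Cut the quotient torus $\mathbb C^*/a^{\mathbb Z}$ of the attracting fixed point along a shortest closed geodesic through the image of the critical point. The result is a flat cylinder of modulus $Y\asymp\epsilon/\sigma^2$. Let $\mu$ be a constant of modulus $1$ on the middle half of the cylinder, in the flat coordinate, and zero elsewhere. Its lift to $\D$ is an invariant Beltrami coefficient which moves the multiplier with speed $|\dot a|\asymp\epsilon$. The set $\mathcal G$ where the lift is non-zero is the \emph{garden}. By \eqref{eq:bessel}, the upper bound in Theorem \ref{thm:two} follows from:

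\begin{lemma}
In the coordinate $\zeta$, $\Area(\mathcal G)\lesssim1/Y$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is large. The geodesic then has a rotation number $p/q$, and the cylinder lifts to $q$ strips in $\D$ which emanate from the fixed point. On each strip, $f^{\circ q}$ generates the deck group. The union of the middle halves of the strips is the \emph{flower} $\mathcal F$, and
$$\mathcal G=\mathcal F\cup\bigcup_{n\ge0}f^{-n}(\iota\mathcal F).$$
For $z\in\mathcal F$, the hyperbolic distance from $z$ to $f^{\circ q}(z)$ is $O(1/Y)$ in the strip, and hence in $\D$. The function $\log(1-|z|^2)$ is $1$-Lipschitz in the hyperbolic metric and increases along orbits. By \eqref{eq:height}, $|\zeta+c|\lesssim Y^{-1/2}$ on $\mathcal F$. Since $1-|c|\asymp\sqrt\epsilon\lesssim Y^{-1/2}$, the sets $\mathcal F$ and $\iota\mathcal F$ lie in balls of radius $O(Y^{-1/2})$ about $\zeta=-\hat c$ and $\zeta=\hat c$ respectively.

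The post-critical set is contained in the union of $\{|z|\le|c|\}$ and its reflection, so it misses the half-plane $H=\{\re(\zeta/\hat c)>0\}$. All inverse branches $g$ of all iterates of $f$ are therefore univalent on $H$, and they omit the critical point $\zeta=\infty$. Let $B_0$ be a ball of small fixed radius about $\zeta=\hat c/2$. By \eqref{eq:height}, one application of $f$ to a point of $B_0$ increases $1-|z|^2$ by a definite factor. Hence no orbit returns to $B_0$, and the sets $g(B_0)\subset\D$ are pairwise disjoint. By Koebe's distortion theorem,
$$\sum_g\Area g(\iota\mathcal F)\lesssim\frac1Y\sum_g\Area g(B_0)\le\frac\pi Y .\qedhere$$
\end{proof}

\section{Degree Two: the Lower Bound}

In this section, we estimate the tangent vector to the path $f_t=e^{it}f$, for which $|\dot a|=|a|$. Since the metric is Hermitian, one direction suffices.

\subsection{A positive function on the circle}
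On $S^1$, we have $|f'|=1+P$, where $P=|\iota'|=\epsilon/|z+a|^2$. Since $|z+a|^2+\epsilon=2|z-c|^2/(1+|c|^2)$,
\begin{equation}\label{eq:Q}
Q:=\frac P{1+P}=\frac{\epsilon\,(1+|c|^2)}{2|z-c|^2}=\frac{\sqrt\epsilon}2\,\Bigl|\frac{d\zeta}{dz}\Bigr| .
\end{equation}
Let $-T$ be the angular velocity at $t=0$ of the conjugacy from $f$ to $f_t$ on the circle. Differentiating the conjugacy equation gives
\begin{equation}\label{eq:T}
|f'|\,T=1+T\circ f,\qquad\text{so that}\qquad T=\sum_{n\ge1}\frac1{|(f^{\circ n})'|} .
\end{equation}
Put $U=TQ$. By \eqref{eq:T} and \eqref{eq:Q}, $T\circ\iota=TP$ and $Q\circ\iota=Q/P$. Thus $U\circ\iota=U$, and so $\int U\,dm=\int UP\,dm$. The sum of these two integrals is $\int TP\,dm$, which equals $1$ by \eqref{eq:T} and the invariance of $m$. Therefore
\begin{equation}\label{eq:mean}
\int U\,dm=1/2 .
\end{equation}

The velocity field of the conjugacy differs from $v$ by a vector field which is holomorphic outside the disk. In the coordinate $\zeta$, it equals $-2\epsilon^{-1/2}U\,i\zeta\,\partial_\zeta$, with $U$ real and even. Lemma \ref{lem:normtwo} gives
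$$\|\dot f\|^2_{\ren}=\frac{12\pi}{\epsilon}\,[U]^2,\qquad [U]^2:=\sum_{k\in\mathbb Z}|k||\hat U(k)|^2=\iint\frac{|U(x)-U(y)|^2}{|x-y|^2}\,dm\,dm .$$
The seminorm $[U]$ is M\"obius invariant, so we may compute it in the coordinate $z$. Our goal is to show that $[U]\gtrsim\sigma/\epsilon$.

\subsection{The time needed to expand}

\begin{lemma}\label{lem:time}
On the unit circle, $T\lesssim1/\sigma$.
\end{lemma}

\begin{proof}
Divide the circle into $M\asymp1/\sigma$ arcs of length at most $\sigma/2$. Consider an orbit $x_0,\dots,x_k$ with $1\le k\le2M$ which starts and ends in the same arc. We claim that
\begin{equation}\label{eq:return}
\sum_{j<k}Q(x_j)\gtrsim k\sigma .
\end{equation}

The angular velocity of $f_t^{\circ j}(x_0)$ with respect to $t$ is at least $j$, and it increases with $j$. Hence for some $|t|\le\sigma/(2k)$, we have $f_t^{\circ k}(x_0)=x_0$, and $f_t^{\circ j}(x_0)$ is within $\sigma/2$ of $x_j$ for all $j\le k$. Since $\sigma\lesssim1-|c|$, the values of $Q$ on the two orbits are comparable by \eqref{eq:Q}.

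Let $l$ be the exact period of the new orbit and $\lambda$ be its multiplier, and put $a_t=e^{it}a$. All fixed points of $f_t^{\circ l}$ on the circle have real multipliers greater than $1$. The holomorphic index formula therefore gives
$$\frac l{\lambda-1}\le\frac{1-|a|^{2l}}{|1-a_t^l|^2}\le\frac{l\epsilon}{|1-a_t^l|^2} .$$
We have $|1-a_t^l|\ge\sigma-l|t|\ge\sigma/2$. Since $l\epsilon\lesssim l\sigma\lesssim1$, we also have $|1-a_t^l|\ge1-|a|^l\gtrsim l\epsilon$. Multiplying these bounds shows that $\lambda-1\gtrsim l\sigma$. Now $Q\ge\frac12\min(P,1)$, and $\log\lambda$ is at most the sum of $P$ over the cycle. The sum of $Q$ over the cycle is thus at least $\frac12\min(\log\lambda,1)\gtrsim l\sigma$. The cycle is traversed $k/l$ times, which proves \eqref{eq:return}.

Now take any orbit $x_0,\dots,x_{2M}$. Cut it after its last visit to the arc that contains $x_0$, and repeat with the remainder. This produces at most $M$ pieces, each of which starts and ends in a single arc. Together, they contain at least $M$ steps. Since $\log|f'|\ge Q$, the claim gives $\log|(f^{\circ2M})'|\gtrsim M\sigma\gtrsim1$ on the whole circle. Summing the series \eqref{eq:T} in blocks of length $2M$ proves the lemma.
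\end{proof}

\subsection{Proof of the lower bound}
Put $R=\epsilon/\sigma$. By Lemma \ref{lem:time} and \eqref{eq:Q},
$$0<U(z)\lesssim R/|z-\hat c|^2 .$$
We can therefore fix an absolute constant $C$ so that, whenever $CR\le1/2$, the arc $L$ centered at $\hat c$ with $m(L)=CR$ satisfies $\int_{S^1\setminus L}U\,dm\le1/6$.

\medskip
\noindent\emph{Case 1: $CR\le1/2$.} Let $L'$ be an arc of the same length adjacent to $L$. By \eqref{eq:mean}, the averages of $U$ over $L$ and $L'$ differ by at least $1/(6CR)$. Restricting the double integral to $L\times L'$ and using the Cauchy-Schwarz inequality, we obtain $[U]\gtrsim1/R$.

\medskip
\noindent\emph{Case 2: $CR>1/2$.} Here it suffices to show that $[U]\gtrsim1$. Suppose that $[U]\to0$ along a sequence of parameters $a\to a_0$ with $\sigma\lesssim\epsilon$. By Theorem \ref{thm:kahler}, $|a_0|=1$, so $c\to-a_0$. By \eqref{eq:mean}, $U\to1/2$ in $L^2(m)$.

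The vector $\epsilon\dot f$ is represented by a Beltrami coefficient of bounded norm. Hence $\epsilon T\,iz\,\partial_z$ extends to a vector field on the sphere which vanishes at $0$ and $\infty$ and has bounded $\overline\partial$-derivative. The functions $\epsilon T$ are therefore equicontinuous. In view of \eqref{eq:Q}, $U\to1/2$ uniformly on compact subsets of $S^1\setminus\{-a_0\}$.

The fixed point of $f$ on the circle is $\beta=(1-a)/(1-\overline a)$. It satisfies $\iota(\beta)=-1$ and $|\beta+a|=\epsilon/|1-a|$. By \eqref{eq:T}, $T(\beta)=1/P(\beta)$, so
$$U(-1)=U(\beta)=\frac1{1+|1-a|^2/\epsilon} .$$
If $a_0\ne1$, then $U(-1)\to0$, which is a contradiction. Suppose that $a_0=1$. Any $k$ with $|1-a^k|\lesssim\epsilon$ is bounded, because $|1-a^k|\ge1-|a|^k$. Hence $\sigma\lesssim\epsilon$ implies $|1-a|\lesssim\epsilon$. Then $\beta$ stays away from $-a_0$ while $U(\beta)\to1$, which is again a contradiction.

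\medskip
In both cases, $\|\dot f\|_{\ren}\gtrsim\sigma/\epsilon^{3/2}$. This completes the proof of Theorem \ref{thm:two}.

\end{document}
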